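\documentclass[reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\hs}{\widehat{\sigma}}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Recurrence for Weak Bernoulli Group Extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Varopoulos's classification of recurrent groups from independent increments to all stationary weak Bernoulli increments. No mixing rate, moment condition, symmetry or Markov structure is assumed. We show that every recurrent walk of this kind on a countable group is cohomologous to a walk on a subgroup whose finitely generated subgroups are virtually $\Z^d$ with $d\le2$. This is false for increments which are only Bernoulli. As a first application we obtain Jaerisch's conjecture on recurrent potentials, for all countable Markov shifts and all potentials of bounded distortion. As a second, we show that in any proper action with a contracting element, the quotient by a normal subgroup of divergence type is a recurrent group.
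\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Let $G$ be a countable group, and let $\PP$ be a probability measure on $\Omega:=G^{\Z}$ which is invariant under the left shift $\sigma$. The coordinates $x_n$ are the increments of the stationary random walk $S_n:=x_0x_1\cdots x_{n-1}$. The associated \emph{group extension}
\[
\hs:\Omega\times G\to\Omega\times G,\qquad \hs(x,g):=(\sigma x,gx_0),
\]
preserves the product of $\PP$ with counting measure. The walk is \emph{recurrent} if almost surely $S_n=\id$ for infinitely many $n$. For ergodic $\PP$ this is equivalent to conservativity of $\hs$, and it suffices that infinitely many returns occur with positive probability.

For $J\subset\Z$ write $x_J:=(x_n)_{n\in J}$. We call $x_{(-\infty,0)}$ the \emph{past} and $x_{[0,\infty)}$ the \emph{future}. Let $\beta(n)$ be the total variation distance between the joint law of $(x_{(-\infty,0)},x_{[n,\infty)})$ and the product of its two marginals. The process is \emph{weak Bernoulli} (also called absolutely regular, or $\beta$-mixing) if $\beta(n)\to0$.

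We call $G$ a \emph{recurrent group} if each of its finitely generated subgroups is finite or contains $\Z$ or $\Z^2$ with finite index. Kesten \cite{Ke} asked which groups carry an irreducible recurrent walk with independent increments. By Varopoulos's theorem \cite{Va}, these are exactly the recurrent groups (see \cite[Section 3]{Wo}, and \cite[Section 2]{GR} for groups which are not finitely generated). For increments governed by a H\"older potential on a Markov shift, Jaerisch \cite{Ja} proved that recurrence forces $G$ to be amenable. He conjectured that, for finite alphabets, it forces $G$ to be recurrent. Our main result shows that the classification holds for every weak Bernoulli process.

\begin{thm}\label{thm:main}
Suppose that $\PP$ is weak Bernoulli and that the walk is recurrent. Then there exist a recurrent subgroup $H\le G$ and a measurable map $u:\Omega\to G$ such that the following hold.
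\begin{enumerate}
\item Almost surely, $u(x)\,x_0\,u(\sigma x)^{-1}\in H$.
\item The $H$-extension defined by this cocycle is conservative and ergodic.
\item The map $u$ agrees almost surely with a function of the past, and also with a function of the future.
\end{enumerate}
\end{thm}

For instance, a recurrent weak Bernoulli walk on $\Z^d$ differs by a coboundary from a walk on a subgroup of rank at most two. We have not found this statement in the literature, even for $d=3$.

\begin{cor}\label{cor:class}
A countable group $G$ is recurrent if and only if $\hs$ is conservative and ergodic for some weak Bernoulli measure on $G^{\Z}$.
\end{cor}

\begin{proof}
If $G$ is recurrent, take an irreducible recurrent walk with independent increments. Conversely, the set $\{(x,g):g\in Hu(x)\}$ given by Theorem \ref{thm:main} is $\hs$-invariant, so ergodicity gives $H=G$.
\end{proof}

\begin{rem*}
``Weak Bernoulli'' cannot be replaced by ``Bernoulli''. Every countable amenable group is the fibre of an ergodic extension of a Bernoulli shift (\cite{GS}, see also \cite{AW}). The increments of that extension form a factor of a Bernoulli shift, and hence a Bernoulli process. So for Bernoulli increments nothing can be added to the amenability obtained from Zimmer's theorem \cite{Zi}, as used in \cite{Ja}.
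\end{rem*}

Theorem \ref{thm:main} rests on an estimate for the law of $S_n$. Let $\cF_J$ be the $\sigma$-algebra generated by $x_J$, and let $\Pi(\omega)\in G$ be the product of the letters of a word $\omega$.

\begin{defn}\label{def:switch}
A finite set $F\subset G$ containing $\id$ is a \emph{switching set} if there are $\ell\ge1$, $a,b\in G$ and words $\omega_f\in G^\ell$ with $\Pi(\omega_f)=afb$, such that with positive probability
\[
\PP\big(x_{[0,\ell)}=\omega_f\,\big|\,\cF_{\Z\setminus[0,\ell)}\big)>0\quad\text{for all }f\in F.
\]
\end{defn}

\begin{thm}\label{thm:decay}
Let $\PP$ be weak Bernoulli. Let $F$ be a switching set such that, for some $c,d>0$,
\begin{equation}\label{eq:growth}
\card\big((F\cup F^{-1})^r\big)\ge cr^d\quad\text{for all }r\ge1.
\end{equation}
Then there are events $\Omega_1\subset\Omega_2\subset\cdots$, whose union has full measure, such that for all $N$ and all $\epsilon>0$,
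\[
\sup_{g\in G}\PP\big(\Omega_N\cap\{S_n=g\}\big)=O\big(n^{-d/2+\epsilon}\big).
\]
In particular, if $d>2$, then almost surely the walk visits each element only finitely often.
\end{thm}

The exponent $d/2$ is that of simple random walk on $\Z^d$, so it cannot be improved. The link to the thermodynamic formalism is the next theorem, in which $I^*$ denotes the free semigroup on a countable set $I$.

\begin{thm}\label{thm:weights}
Let $\Psi:I^*\to G$ be a surjective homomorphism. Let $w_s:I^*\to(0,\infty)$, $s\in[0,1]$, be weights which increase to $w_0$ as $s\downarrow0$. Suppose that, for some $C\ge1$,
\begin{equation}\label{eq:qm}
C^{-1}w_s(\omega)w_s(\tau)\le w_s(\omega\tau)\le Cw_s(\omega)w_s(\tau)\quad\text{for all }s,\omega,\tau.
\end{equation}
If $\sum_{\Psi(\omega)=\id}w_s(\omega)$ is finite for $s>0$ and infinite for $s=0$, then $G$ is recurrent.
\end{thm}

Dependent increments are usually treated through a spectral gap for a transfer operator, which is not available here. Instead, we cut a time interval into a large but fixed number $K$ of blocks. Conditionally on short windows around the cuts, the blocks are independent up to a small error in total variation. A Kolmogorov--Rogozin type inequality in Hilbert space (Lemma \ref{lem:KR}) shows that passing to the next scale increases the spread of the walk by a factor of order $\sqrt K$. Its conclusion is insensitive to small errors, so the errors do not accumulate over the scales. This controls the law of $S_n$ outside a set of small probability. We then remove that set by using logarithmically many cuts at which the past has bounded influence on the future.

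Section \ref{sec:prelim} contains preliminaries on growth, weak Bernoulli processes and contracting elements, and Section \ref{sec:proofs} contains the proofs. We first give two applications and comment on related work.

\subsection{Group-extended Markov systems}

We use the setting of \cite{Ja}. Let $\Sigma$ be a one-sided Markov shift over a countable alphabet, and let $\Psi$ be a homomorphism from the free semigroup on this alphabet to $G$. Suppose that the extension $(x,g)\mapsto(\sigma x,g\Psi(x_1))$ of $\Sigma$ is irreducible. A potential $\varphi:\Sigma\to\R$ has \emph{bounded distortion} if the oscillation of $\varphi_n:=\sum_{i<n}\varphi\circ\sigma^i$ on cylinders of length $n$ is bounded, uniformly in $n$ and in the cylinder. Fix a letter $a$ and put
\[
Z_n:=\sum_{\sigma^nx=x,\ x_1=a,\ \Psi(x_1\cdots x_n)=\id}\e^{\varphi_n(x)},\qquad \mathcal P:=\limsup_{n\to\infty}\frac1n\log Z_n .
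\]
The lifted potential is \emph{recurrent} if $\mathcal P<\infty$ and $\sum_n\e^{-n\mathcal P}Z_n=\infty$.

\begin{cor}\label{cor:markov}
If $\varphi$ has bounded distortion and its lift is recurrent, then $G$ is recurrent.
\end{cor}

\begin{proof}
Let $I$ be the set of first return loops at $a$. A word $\omega\in I^*$ determines a periodic point $x\in[a]$ together with a period $n$. Put $w_s(\omega):=\exp(\varphi_n(x)-n(\mathcal P+s))$. Bounded distortion gives \eqref{eq:qm}, and irreducibility gives $\Psi(I^*)=G$. The sequence $Z_n$ is supermultiplicative up to a constant, so each $Z_n$ is finite. The series in Theorem \ref{thm:weights} equals $\sum_n\e^{-n(\mathcal P+s)}Z_n$, and the theorem applies.
\end{proof}

The conjecture in \cite[Section 1.4]{Ja} is the case of a finite alphabet and a H\"older potential. It was proved there for potentials depending on one coordinate.

\subsection{Normal subgroups of divergence type}

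Let $\Gamma$ act properly by isometries on a proper geodesic space $(X,d)$. Fix $o\in X$ and write $|g|:=d(o,go)$. We say that $\varphi:\Gamma\to\R$ is \emph{coarsely additive} if for each $C$ there is $C'$ such that
\[
|gh|\ge|g|+|h|-C\quad\Longrightarrow\quad|\varphi(gh)-\varphi(g)-\varphi(h)|\le C'.
\]
Examples are $\varphi=0$, quasimorphisms, and integrals of H\"older potentials along geodesics as in \cite{PPS}. A subgroup $N$ is of \emph{divergence type} for $\varphi$ if the series $\sum_{g\in N}\e^{\varphi(g)-s|g|}$ has a finite critical exponent $\delta$ and diverges at $s=\delta$.

\begin{thm}\label{thm:geom}
Suppose that $\Gamma$ contains a contracting element. If a normal subgroup $N$ of $\Gamma$ is of divergence type for some coarsely additive $\varphi$, then $\Gamma/N$ is a recurrent group.
\end{thm}

The theorem covers non-elementary proper actions on Gromov hyperbolic spaces, proper CAT(0) actions with a rank one element, and mapping class groups acting on Teichm\"uller space. Neither cocompactness nor finite generation is assumed. In such spaces the orbit distance is additive along geodesics only up to bounded errors, and so H\"older theory does not apply.

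For $\varphi=0$ it is known that $N$ and $\Gamma$ have the same critical exponent. This is due to Matsuzaki and Yabuki for Kleinian groups \cite{MY}, and it was extended to hyperbolic spaces in \cite{MYJ} and to actions with a contracting element in \cite{Co}. Theorem \ref{thm:geom} describes the quotient.

\subsection{Related work}

Rees \cite{Re} and Guivarc'h \cite{Gu} established the threshold $d\le2$ for $\Z^d$-covers. Gomez and Terhesiu \cite{GT} recently did so for extensions of Gibbs--Markov maps by $\Z^d\rtimes\Z/2\Z$, under a symmetry assumption. These works use Fourier analysis. Real-valued walks with weak Bernoulli increments were studied by Berbee \cite{Be}, and concentration functions of mixing sums by Yoshihara \cite{Yo} and Bradley \cite{Br1}. Sufficient conditions for the recurrence of stationary walks are surveyed in \cite{Sc}. We do not know whether Theorem \ref{thm:main} holds under Rosenblatt's strong mixing condition, which is weaker than ours.

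\section{Preliminaries}\label{sec:prelim}

\subsection{Growth}

Recurrence of groups passes to subgroups and to overgroups of finite index. If a finite set $F\ni\id$ generates a group which is not recurrent, then \eqref{eq:growth} holds with $d=3$. This follows from Gromov's theorem, in the form due to van den Dries and Wilkie, and from Bass's formula (see \cite[Section 3]{Wo}).

The group $G$ acts on the real space $\ell^2(G)$ by left translation, and $\mu*v=\sum_g\mu(g)\,gv$. The next lemma is the averaging argument of Coulhon and Saloff-Coste \cite{CS}.

\begin{lem}\label{lem:nash}
Assume \eqref{eq:growth}. There is $c_1>0$ such that, whenever $M\ge1$ and $\|v\|_1\le M\|v\|_2$,
\[
\max_{f\in F}\|fv-v\|_2\ge c_1M^{-2/d}\|v\|_2 .
\]
\end{lem}

\begin{proof}
Put $r:=\lceil(4M^2/c)^{1/d}\rceil$, and let $\bar v$ be the average of $gv$ over $g\in(F\cup F^{-1})^r$. Then $\|\bar v\|_2\le(cr^d)^{-1/2}\|v\|_1\le\|v\|_2/2$, while $\|v-\bar v\|_2\le r\max_f\|fv-v\|_2$.
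\end{proof}

\subsection{Weak Bernoulli processes}

In this subsection $\PP$ is weak Bernoulli. For measures, $\|\cdot\|$ denotes total variation, normalised as a supremum over events. Let $\PP^\otimes$ be the product of the laws of the past and of the future. The following fact is classical (cf.\ \cite[Chapter 4]{Be}).

\begin{lem}\label{lem:ac}
$\PP$ is absolutely continuous with respect to $\PP^\otimes$.
\end{lem}

\begin{proof}
Let $\PP^\otimes(A)=0$. Let $A_n$ be the set of pairs $(x_{(-\infty,0)},x_{[n,\infty)})$ which can be completed to a point of $A$ by some word $\omega\in G^n$ with $\PP(x_{[0,n)}=\omega\mid\cF_{[n,\infty)})>0$. Then $A_n$ is null for the product of the marginals. Since $G^n$ is countable, $\PP$-almost every $x\in A$ projects into $A_n$. Hence $\PP(A)\le\beta(n)$ for all $n$.
\end{proof}

Write $\rho:=d\PP/d\PP^\otimes$. Given $L\ge1$, define the \emph{windows} $W_t:=x_{[t-L,t+L)}$ and the random variables
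\begin{align*}
\eta^+&:=\big\|\PP(x_{[L,\infty)}\in\cdot\mid\cF_{(-\infty,L)})-\PP(x_{[L,\infty)}\in\cdot\mid W_0)\big\|,\\
\eta^-&:=\big\|\PP(x_{(-\infty,-L)}\in\cdot\mid\cF_{[-L,\infty)})-\PP(x_{(-\infty,-L)}\in\cdot\mid W_0)\big\|.
\end{align*}

\begin{lem}\label{lem:window}
$\E\eta^\pm\to0$ as $L\to\infty$.
\end{lem}

\begin{proof}
Let $\QQ$ have density $\E^\otimes[\rho\mid W_0]$ with respect to $\PP^\otimes$. By martingale convergence, $\|\PP-\QQ\|\to0$. Under $\QQ$, the law of $x_{[L,\infty)}$ given $\cF_{(-\infty,L)}$ is $\kappa:=\PP(x_{[L,\infty)}\in\cdot\mid x_{[0,L)})$. If we sample $x_{(-\infty,L)}$ from $\PP$ and the rest from $\kappa$, we therefore obtain a measure within $2\|\PP-\QQ\|$ of $\PP$. In other words,
\[
\E\big\|\PP(x_{[L,\infty)}\in\cdot\mid\cF_{(-\infty,L)})-\kappa\big\|\le2\|\PP-\QQ\|.
\]
As $\kappa$ depends only on $W_0$, the same bound holds with $W_0$ in place of $\cF_{(-\infty,L)}$. Hence $\E\eta^+\le4\|\PP-\QQ\|$. The case of $\eta^-$ is symmetric.
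\end{proof}

For $m\ge2L$, let $\mu_m$ be the conditional law of $S_m$ given $(W_0,W_m)$. This is a random probability measure on $G$. Put $\mu_m^{(i)}:=\mu_m\circ\sigma^{(i-1)m}$.

\begin{lem}\label{lem:blocks}
Let $m\ge2L$ and $K\ge1$.
\begin{enumerate}
\item If $\Theta$ is a concave function on the probability measures on $G$ which is $1$-Lipschitz in total variation, then
\[
\E\,\Theta(\mu_{Km})\ge\E\,\Theta\big(\mu_m^{(1)}*\dots*\mu_m^{(K)}\big)-2K\,\E\eta^+ .
\]
\item Suppose that $\beta(m-2L)\le1/K$ and that $\chi$ takes values in $[0,1]$. Then every sum of at most $K$ of the variables $\chi(\mu_m^{(i)})$, with distinct indices, has variance at most $4K$.
\end{enumerate}
\end{lem}

\begin{proof}
We define two laws for $x_{[-L,Km+L)}$. Under $\QQ$, sample $x_{[-L,m+L)}$ from $\PP$. Then, for $i=1,\dots,K-1$, sample $x_{[im+L,(i+1)m+L)}$ from its conditional law given $W_{im}$ alone. Changing one step at a time gives $\|\PP-\QQ\|\le K\E\eta^+$. Under $\QQ$, given all the windows $W_{im}$, the products of the $K$ blocks $x_{[(i-1)m,im)}$ are independent with laws $\mu_m^{(i)}$.

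Let $\QQ'$ have the same conditional law given the windows as $\QQ$, but let the windows have their law under $\PP$. Then $\|\PP-\QQ'\|\le2K\E\eta^+$. Since $(W_0,W_{Km})$ has the same law under $\PP$ and $\QQ'$,
\[
\E\big\|\mu_{Km}-\E[\mu_m^{(1)}*\dots*\mu_m^{(K)}\mid W_0,W_{Km}]\big\|\le2K\E\eta^+ .
\]
Jensen's inequality now gives (1). For (2), terms whose indices differ by at least two have covariance at most $\beta(m-2L)$.
\end{proof}

\subsection{Contracting elements}\label{sub:contr}

Let $\pi_Y$ denote nearest point projection to a closed set $Y\subset X$. The set $Y$ is \emph{$\alpha$-contracting} if $\diam\pi_Y(\gamma)\le\alpha$ for each geodesic $\gamma$ at distance at least $\alpha$ from $Y$. An element $f\in\Gamma$ is \emph{contracting} if $n\mapsto f^no$ is a quasi-isometric embedding with contracting image. Assume that $\Gamma$ has such an element and is not virtually cyclic. We need the following facts from \cite[Section 2]{Co}.

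Every infinite normal subgroup of $\Gamma$ contains a contracting element $f$. It lies in a maximal virtually cyclic subgroup $E$, and $Y_0:=Eo$ is $\alpha$-contracting for some $\alpha$ and has stabiliser $E$. If $p,q$ are projections of $y,z$ to $Y_0$ and $d(p,q)>\alpha$, then
\begin{equation}\label{eq:proj}
d(y,z)\ge d(y,p)+d(p,q)+d(q,z)-8\alpha .
\end{equation}

The family $\mathbf Y$ of translates of $Y_0$ satisfies the projection axioms of Bestvina, Bromberg and Fujiwara (see \cite[Lemma 4.1]{HLY} and \cite[Section 2]{AC}). Hence \cite[Theorem 4.1]{BBFS} provides $\theta_0>0$ and $\Gamma$-invariant numbers $d_Y(Z,Z')$, for $Y\in\mathbf Y$ and $Z,Z'\in\mathbf Y\setminus\{Y\}$, with the following properties. They differ from $\diam(\pi_Y(Z)\cup\pi_Y(Z'))$ by a bounded amount, they are symmetric, they satisfy the triangle inequality, and $d_Y(Z,Z)\le\theta_0$. For given $Z,Z'$, only finitely many $Y$ have $d_Y(Z,Z')>\theta_0$. Finally, write $Z\equiv_YZ'$ if $d_Y(Z,\cdot)=d_Y(Z',\cdot)$. Then
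\begin{equation}\label{eq:SP}
d_Y(Z,Z')>\theta_0\quad\Longrightarrow\quad Z\equiv_{Z'}Y .
\end{equation}

\section{Proof of the main results}\label{sec:proofs}

\subsection{Products of independent elements}

For a probability measure $\mu$ on $G$, $M\ge1$ and $t>0$, define
\[
\Delta(\mu;M,t):=\inf_{v,v'}\sum_{g\in G}\mu(g)\Big(1-\exp\Big(-\frac{\|gv-v'\|_2^2}{2t^2\|v\|_2^2}\Big)\Big).
\]
The infimum is over all $v,v'\in\ell^2(G)$ with $0<\|v\|_1\le M\|v\|_2$. For $a>0$, define also
\[
\ex_a(\mu):=\sum_{g\in G}(\mu(g)-a)^+ .
\]
Both functions of $\mu$ take values in $[0,1]$ and are $1$-Lipschitz in total variation. The first is concave and the second is convex.

The next lemma is the key step. The use of martingales in Hilbert space for diffusive lower bounds is familiar from work of Erschler and of Lee and Peres \cite{LP}. We need a version without moments, and we obtain it from the Gaussian kernel.

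\begin{lem}\label{lem:KR}
Let $M,R\ge1$ and $0<t\le1/2$. If $\sum_{j=1}^K\Delta(\mu_j;2M,t/R)\ge R^2$, then
\[
\Delta(\mu_1*\dots*\mu_K;M,t)\ge1/50 .
\]
\end{lem}

\begin{proof}
Put $\delta:=1/50$, and suppose that the conclusion fails. Choose $v,v'$ which witness this, with $\|v\|_2=1$. Let $k(y,z):=\exp(-\|y-z\|_2^2/2t^2)$. Then $k(y,z)=\langle\Phi(y),\Phi(z)\rangle$, where
\[
\Phi(y):=\e^{-\|y\|_2^2/2t^2}\bigoplus_{n\ge0}\frac{(y/t)^{\otimes n}}{\sqrt{n!}} .
\]
The group $G$ acts isometrically on the target Hilbert space, and $g\Phi(y)=\Phi(gy)$. Let $g_1,\dots,g_K$ be independent with laws $\mu_1,\dots,\mu_K$. For $1\le j\le K+1$, put
\[
\zeta_j:=\E\,\Phi(g_j\cdots g_Kv),\qquad\psi_j(y):=\langle\zeta_j,\Phi(y)\rangle=\E\,k(g_j\cdots g_Kv,y).
\]
We have $\zeta_j=\E[g_j\zeta_{j+1}]$ and $\|\zeta_1\|\ge\psi_1(v')>1-\delta$. Therefore
\begin{equation}\label{eq:mart}
\sum_{j=1}^K\E\|g_j\zeta_{j+1}-\zeta_j\|^2=1-\|\zeta_1\|^2\le2\delta .
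\end{equation}

Since $\psi_j$ is an average of translates of $\psi_{j+1}$, we have $\sup\psi_j>1-\delta$ for all $j$. Each $\psi_j$ is weakly upper semicontinuous and vanishes at infinity, so it attains its maximum at some $v_j$. The equation $\nabla\psi_j(v_j)=0$ expresses $v_j$ as a convex combination of translates of $v$. Hence $\|v_j\|_1\le M$. Moreover $k(gv,v_j)>1-\delta>\e^{-1/2}$ for some $g$, so $\|v_j\|_2\ge1-t\ge1/2$. Thus $\|v_j\|_1\le2M\|v_j\|_2$.

We claim that, for all $z$,
\begin{equation}\label{eq:stable}
\psi_j(v_j)-\psi_j(z)\ge\tfrac12\big(1-k(v_j,z)\big).
\end{equation}
Write $k:=k(v_j,z)$. Let $V$ be the span of $\Phi(v_j)$ and the range of the derivative $D\Phi(v_j)$. Differentiating the kernel shows that $tD\Phi(v_j)$ is an isometry whose range is orthogonal to $\Phi(v_j)$, and that $\langle\Phi(z),tD\Phi(v_j)h\rangle=k\langle z-v_j,h\rangle/t$. So the projection of $\Phi(z)$ to $V$ has squared norm $k^2(1-2\log k)\ge k^2(3-2k)$. The component of $\Phi(z)$ orthogonal to $V$ then has squared norm at most
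\[
1-3k^2+2k^3=(1-k)^2(1+2k)\le3(1-k)^2 .
\]
Since $v_j$ is a critical point, $\zeta_j=\psi_j(v_j)\Phi(v_j)+\zeta'$ with $\zeta'\perp V$ and $\|\zeta'\|^2\le2\delta$. Consequently $\psi_j(v_j)-\psi_j(z)\ge(1-\delta-\sqrt{6\delta})(1-k)$, which proves \eqref{eq:stable}.

Now fix $g\in G$ and write $k:=k(gv_{j+1},v_j)$. Add \eqref{eq:stable} for $j$ at $z=gv_{j+1}$ to \eqref{eq:stable} for $j+1$ at $z=g^{-1}v_j$. This gives
\[
1-k\le\big\langle\zeta_j-g\zeta_{j+1},\,\Phi(v_j)-\Phi(gv_{j+1})\big\rangle\le\|\zeta_j-g\zeta_{j+1}\|\sqrt{2(1-k)} .
\]
So $1-k\le2\|\zeta_j-g\zeta_{j+1}\|^2$, and \eqref{eq:mart} yields $\sum_j\E[1-k(g_jv_{j+1},v_j)]\le4\delta$. Test $\Delta(\mu_j;2M,t/R)$ with the pair $(v_{j+1},v_j)$. Using $\|v_{j+1}\|_2\ge1/2$, and $1-\e^{-\lambda y}\le\lambda(1-\e^{-y})$ for $\lambda=4R^2\ge1$, we obtain
\[
\sum_j\Delta(\mu_j;2M,t/R)\le16\delta R^2<R^2 .
\]
This is a contradiction.
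\end{proof}

\begin{lem}\label{lem:elem}
\begin{enumerate}
\item If $\|v\|_1\le M\|v\|_2$, then $\|\mu*v\|_2^2\le\big(1-\tfrac12\Delta(\mu;M,\tfrac12)\big)\|v\|_2^2$.
\item A convolution of probability measures which includes $\mu_1,\dots,\mu_n$ among its factors can be written as $v+r$. Here $0\le v\le na$ pointwise, and $r\ge0$ has mass $\prod_i\ex_a(\mu_i)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), take $v'=\mu*v$ and use $1-\e^{-y}\le y$ and $\sum_g\mu(g)\|gv-v'\|_2^2=\|v\|_2^2-\|v'\|_2^2$. For (2), write $\mu_i=\min(\mu_i,a)+(\mu_i-a)^+$ and expand. Let $r$ be the term which uses $(\mu_i-a)^+$ for every $i$. Group the other terms by the first $i$ for which $\min(\mu_i,a)$ is used. Each group is bounded pointwise by $a$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:decay}}

Let $\nu_m$ be the law of $S_m$. We first bound its atoms outside a set of small mass.

\begin{prop}\label{prop:typical}
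Under the hypotheses of Theorem \ref{thm:decay}, let $0<\epsilon<d/2$ and $0<\xi\le1/2$. There are integers $K,m_0\ge2$ and a constant $C$ such that
\[
\ex_{a_j}(\nu_{m_j})\le\xi\quad\text{for all }j\ge0,\qquad\text{where }m_j:=m_0K^j,\quad a_j:=CK^{-j(d/2-\epsilon)}.
\]
\end{prop}

\begin{proof}
Choose $p>0$ and $O\in\cF_{\Z\setminus[0,\ell)}$ of positive measure such that all the conditional probabilities in Definition \ref{def:switch} are at least $p$ on $O$. Put $\theta:=\min(p\,\PP(O)/3,1/100)$. Let $K=2n$ be an even integer which is sufficiently large in terms of $\theta,d,\epsilon,\xi$ only. By Lemma \ref{lem:window}, choose $L$ with
\[
2K\,\E\eta^+\le\min(1/200,\xi/5).
\]
Then choose $m_0\ge2L+\ell$ with $\beta(m_0-2L)\le1/K$. Lemma \ref{lem:blocks} now applies at every scale $m_j$.

\emph{Step 1: the first scale.} We show that
\begin{equation}\label{eq:base}
\E\,\Delta(\mu_{m_0};M,t)\ge\theta\quad\text{whenever }t\le\tfrac12c_1M^{-2/d}.
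\end{equation}
By concavity, we may replace $\mu_{m_0}$ by the law of $S_{m_0}$ given all coordinates outside $[L,L+\ell)$. On $\sigma^{-L}O$, there are $a',b'\in G$ such that this law gives mass at least $p$ to $a'fb'$ for each $f\in F$. Given $v$ and $v'$, apply Lemma \ref{lem:nash} to $b'v$. For some $f\in F$, the vectors $a'fb'v$ and $a'b'v$ are at least $2t\|v\|_2$ apart. One of them is at least $t\|v\|_2$ away from $v'$. Hence $\Delta\ge p(1-\e^{-1/2})\ge p/3$ on $\sigma^{-L}O$, and \eqref{eq:base} follows.

\emph{Step 2: passing to the next scale.} Put $R:=\sqrt{\theta K}/2\ge1$. Let $t\le1/2$, and suppose that $\E\,\Delta(\mu_{m_j};2M,t/R)\ge\theta$. By Lemma \ref{lem:blocks}(2) and Chebyshev's inequality,
\[
\sum_{i=1}^K\Delta(\mu_{m_j}^{(i)};2M,t/R)\ge\theta K/2\ge R^2
\]
outside an event of probability at most $16/(\theta^2K)\le1/4$. Lemmas \ref{lem:KR} and \ref{lem:blocks}(1) give
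\[
\E\,\Delta(\mu_{m_{j+1}};M,t)\ge\frac34\cdot\frac1{50}-\frac1{200}\ge\theta .
\]
We apply this $j$ times, starting from \eqref{eq:base}. With $M_j:=2^{-j}(c_1R^j)^{d/2}$, we obtain
\begin{equation}\label{eq:spread}
\E\,\Delta(\mu_{m_j};M_j,\tfrac12)\ge\theta\quad\text{whenever }M_j\ge1 .
\end{equation}
For $K$ large we have $R^d/4\ge K^{d/2-\epsilon}$, so that $M_j^2\ge c_1^dK^{j(d/2-\epsilon)}$. In particular, $M_j\ge1$ for all $j$ from some $j_0$ on.

\emph{Step 3: a Nash iteration.} Choose $C\ge5c_1^{-d}K^{d/2}/\xi$ so large that $a_{j_0}\ge1$. We prove by induction that $\E\ex_{a_j}(\mu_{m_j})\le\xi$. By convexity, this implies the proposition.

The claim is trivial for $j\le j_0$. Assume it for some $j\ge j_0$, and write $\mu^{(i)}:=\mu_{m_j}^{(i)}$. We use \eqref{eq:spread}, the induction hypothesis and Lemma \ref{lem:blocks}(2). Outside an event of probability at most $64/(\theta^2K)+256/K\le\xi/5$,
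\[
\sum_{i=1}^n\Delta(\mu^{(i)};M_j,\tfrac12)\ge\frac{\theta n}2\qquad\text{and}\qquad\sum_{i=n+1}^{K}\big(1-\ex_{a_j}(\mu^{(i)})\big)\ge\frac n4 .
\]
Suppose that both inequalities hold. By Lemma \ref{lem:elem}(2), $\mu^{(n+1)}*\dots*\mu^{(K)}=v+r$, where $r$ has mass at most $\e^{-K/8}$, $\|v\|_1\le1$ and $\|v\|_2^2\le Ka_j$. Convolve $v$ on the left with $\mu^{(n)},\dots,\mu^{(1)}$ in turn, and call the result $y$. The $\ell^2$-norm never increases, and Lemma \ref{lem:elem}(1) applies as long as it is at least $1/M_j$. Hence
\[
\|y\|_2^2\le M_j^{-2}+Ka_j\e^{-\theta K/8}.
\]
Since $(y-a)^+\le y^2/a$ pointwise, we get
\[
\ex_{a_{j+1}}\big(\mu^{(1)}*\dots*\mu^{(K)}\big)\le\e^{-K/8}+\frac{K^{d/2}}{c_1^dC}+K^{1+d/2}\e^{-\theta K/8}\le\frac{3\xi}5 .
\]
Lemma \ref{lem:blocks}(1), applied to $-\ex_{a_{j+1}}$, completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
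For a word $\omega$, let $[\omega]$ be the event that the future begins with $\omega$. The quotient $\PP([\omega]\mid\cF_{(-\infty,0)})/\PP[\omega]$, evaluated at $\omega=x_{[0,b)}$, equals $\E^\otimes[\rho\mid\cF_{(-\infty,b)}]$. As $b$ varies, this is a non-negative martingale under $\PP^\otimes$. By Lemma \ref{lem:ac}, its supremum is finite $\PP$-almost surely. Choose $C_0\ge1$ such that the set $\mathcal G$ on which the supremum is at most $C_0$ has measure greater than $9/10$. Call a time $t$ \emph{good} if $\sigma^tx\in\mathcal G$.

We have $\mathcal G\cap[\omega]\subset\{\PP([\omega]\mid\cF_{(-\infty,0)})\le C_0\PP[\omega]\}$, and the latter event depends only on the past. Let $0\le t_1<\dots<t_r<n$. Fix a word of length $n$, cut it at these times, and condition successively on the pasts at $t_r,\dots,t_1$. Summing over the words with product $g$ gives
\begin{equation}\label{eq:chain}
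\PP(S_n=g,\ t_1,\dots,t_r\text{ are good})\le C_0^r\,\big(\nu_{t_1}*\nu_{t_2-t_1}*\dots*\nu_{n-t_r}\big)(g).
\end{equation}
Let $\Omega_N$ be the event that, for all $n\ge N$, at most $n/10$ of the times in $[0,n)$ fail to be good. By the ergodic theorem, $\PP(\Omega_N)\to1$.

Fix $0<\epsilon<d/2$. Put $A:=\epsilon/\log(2C_0^2)$, and apply Proposition \ref{prop:typical} with $\xi:=\min(1/2,\e^{-d/A})$. For large $n\ge N$, let $q:=\lceil A\log n\rceil$. Let $m=m_j$ be the largest scale not exceeding $n/(16q)$, so that $m\ge n/(16qK)$.

Consider the tuples $(t_1,\dots,t_q)$ in $[0,n-m)$ whose entries are more than $m$ apart. On $\Omega_N$, there are at least $(n/2)^q$ of them for which all the times $t_i$ and $t_i+m$ are good. Indeed, choosing the entries one by one, we always have at least $n-m-n/5-3qm\ge n/2$ choices. There are at most $n^q$ tuples in all. For each of them, the convolution in \eqref{eq:chain} for the $2q$ times $t_i,t_i+m$ has $q$ factors equal to $\nu_m$. By Lemma \ref{lem:elem}(2),
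\[
\PP(\Omega_N\cap\{S_n=g\})\le2^qC_0^{2q}\,(qa_j+\xi^q)\le2C_0^2\,n^\epsilon\,(qa_j+n^{-d})=O\big(n^{-d/2+3\epsilon}\big),
\]
uniformly in $g$. The last assertion of the theorem follows from the Borel--Cantelli lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We first reduce to the ergodic case by a Hopf argument.

\begin{lem}\label{lem:hopf}
Under the hypotheses of Theorem \ref{thm:main}, there exist a subgroup $H\le G$ and a map $u$ which satisfy (1), (2) and (3).
\end{lem}

\begin{proof}
Let $p$ be a strictly positive summable function on $G$, viewed as a function on $\Omega\times G$. Let $\phi$ be a bounded function of finitely many coordinates of $x$ and of $g$, with finite support in $g$. By Hopf's ratio ergodic theorem \cite[Section 2.2]{Aa}, the quotient $\sum_{i<n}\phi\circ\hs^i/\sum_{i<n}p\circ\hs^i$ converges almost everywhere. The limit is the conditional expectation of $\phi/p$ on the invariant sets, with respect to the measure weighted by $p$. The denominator diverges, so finitely many terms can be discarded, and the limit is a function of $g$ and the future. Such functions $\phi$ are dense in $L^1$. Hence every invariant set depends, modulo null sets, only on $g$ and the future. Using $\hs^{-1}$, it also depends only on $g$ and the past.

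Let $\mathcal I$ be the $\sigma$-algebra on $\Omega$ of sections at $\id$ of invariant sets. Suppose that $\mathcal I$ has no atom. Then, for each $r$, we can partition $\Omega$ into $r$ members of $\mathcal I$ of measure $1/r$. Each of them is almost surely equal both to a past event and to a future event. So $\PP$ is carried by a union of $r$ rectangles of total $\PP^\otimes$-measure at most $1/r$. This contradicts Lemma \ref{lem:ac}.

Let $A$ be an atom of $\mathcal I$, and let $\widehat A$ be the smallest invariant set containing $A\times\{\id\}$. Then $\hs$ is ergodic on $\widehat A$. Left translations by $G$ commute with $\hs$, so the translates of $\widehat A$ are equal or disjoint. They cover $\Omega\times G$, because $\sigma$ is ergodic. Let $H$ be the stabiliser of $\widehat A$. The fibre of $\widehat A$ over almost every $x$ is a single coset $Hu(x)$, where we take $u(x)$ from a fixed transversal. The level sets of $u$ belong to $\mathcal I$, which gives (3). Invariance of $\widehat A$ gives (1). The map $(x,h)\mapsto(x,hu(x))$ conjugates the $H$-extension to the restriction of $\hs$ to $\widehat A$, which gives (2).
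\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It remains to show that $H$ is recurrent. By (3), the variable $u(\sigma^nx)\,x_n\,u(\sigma^{n+1}x)^{-1}$ is measurable with respect to both $\cF_{[n,\infty)}$ and $\cF_{(-\infty,n]}$. So these variables form a weak Bernoulli process with values in $H$, and its group extension is conservative and ergodic by (2). We may therefore assume that $H=G$ and that $\hs$ is conservative and ergodic.

\emph{Step 1: a recurrent normal subgroup.} Let $D(x)$ be the set of those $g\in G$ for which there are $s\le0\le t$ and a word $\omega$ with
\[
\PP\big(x_{[s,t)}=\omega\mid\cF_{\Z\setminus[s,t)}\big)(x)>0\qquad\text{and}\qquad\Pi(\omega)=(x_s\cdots x_{-1})\,g\,(x_0\cdots x_{t-1}).
\]
Almost surely, the letters which actually occur on a finite set of indices have positive conditional probability, given any set of other coordinates. So $\id\in D(x)$, and the interval $[s,t)$ can be enlarged at will by extending $\omega$ with the letters of $x$. It follows that $D(\sigma x)=x_0^{-1}D(x)x_0$. Thus $(x,g)\mapsto gD(x)g^{-1}$ is $\hs$-invariant. By ergodicity, $D(x)$ is almost surely a fixed set $D$ which is invariant under conjugation. Let $G_0$ be the normal subgroup generated by $D$.

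Every finite set $F\subset D$ containing $\id$ is a switching set, because there are only countably many choices for the interval and the words involved. If $F$ generated a group which is not recurrent, then Theorem \ref{thm:decay} with $d=3$ would contradict recurrence of the walk. Hence $G_0$ is recurrent.

We also note the following consequence of the definition of $D$. Let $\omega,\omega'$ be words on the same finite interval $J$. Suppose that the laws of $x_{\Z\setminus J}$ given $x_J=\omega$ and given $x_J=\omega'$ are not mutually singular. Then, with positive probability, $x_J=\omega$ and $\omega'$ has positive conditional probability given $\cF_{\Z\setminus J}$. Therefore
\begin{equation}\label{eq:congr}
\Pi(\omega)G_0=\Pi(\omega')G_0 .
\end{equation}

\emph{Step 2: $G_0$ has finite index.} Choose $L$ with $\E\eta^\pm<1/100$. By the maximal inequality for martingales, there is a value $\omega_0$ of the window such that
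\[
B:=\Big\{W_0=\omega_0,\quad\sup_{b\ge L}\E[\eta^+\mid\cF_{[-b,L)}]\le\tfrac1{10},\quad\sup_{b\ge L}\E[\eta^-\mid\cF_{[-L,b)}]\le\tfrac1{10}\Big\}
\]
has positive measure. Let $\kappa^-$ and $\kappa^+$ be the laws of $x_{(-\infty,-L)}$ and of $x_{[L,\infty)}$ given $W_0=\omega_0$.

Let $n\ge2L$ and $J:=[-L,n+L)$, and condition on $x_J$ at a point of $B\cap\sigma^{-n}B$. The law of $x_{(-\infty,-L)}$ is then within $\E[\eta^-\mid\cF_J]\le1/10$ of $\kappa^-$. If we condition also on $x_{(-\infty,-L)}$, the law of $x_{[n+L,\infty)}$ is at distance $\eta^+\circ\sigma^n$ from $\kappa^+$, and $\E[\eta^+\circ\sigma^n\mid\cF_J]\le1/10$. So the law of $x_{\Z\setminus J}$ given $x_J$ is within $1/5$ of $\kappa^-\otimes\kappa^+$. No two such laws are mutually singular, and all the words $x_J$ concerned begin and end with $\omega_0$. By \eqref{eq:congr}, the coset $S_nG_0$ is almost surely a constant $\gamma_n\in G/G_0$ on $B\cap\sigma^{-n}B$.

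A weak Bernoulli process is mixing of all orders. So there is $n_0\ge2L$ such that $B\cap\sigma^{-n}B\cap\sigma^{-n-n'}B$ has positive measure for all $n,n'\ge n_0$. Hence $\gamma_{n+n'}=\gamma_n\gamma_{n'}$ for these $n,n'$. It follows that $\gamma_n=\gamma^n$ for $n\ge n_0$, where $\gamma:=\gamma_{n_0+1}\gamma_{n_0}^{-1}$. Since $\hs$ is conservative and ergodic, for each $g\in G$ there are arbitrarily large $n$ with $\PP(B\cap\sigma^{-n}B\cap\{S_n=g\})>0$. So every element of $G/G_0$, including the identity, is a positive power of $\gamma$. Thus $G/G_0$ is finite, and $G$ is recurrent.
\end{proof}

\subsection{Proof of Theorem \ref{thm:weights}}

Write $w:=w_0$. Adjoin to $I^*$ the empty word, with weight $1$ and image $\id$. The symbol $\asymp$ denotes equality up to a factor bounded in terms of the constant $C$ in \eqref{eq:qm}.

\emph{Step 1: normalising the weights.} This step replaces the construction of the homomorphism in \cite[Lemma 3.1]{Ja}. Put $R_s(g):=\sum_{\Psi(\omega)=g}w_s(\omega)$. By prefixing fixed words we see that, for each $g$, the ratio $R_s(g)/R_s(\id)$ is bounded away from $0$ and $\infty$ for $s\in(0,1]$. Along some sequence $s\downarrow0$, these ratios converge to a function $h:G\to(0,\infty)$. Also $R_s(\id)\to\infty$. Let $\mathcal U$ be a set of words, none of which is a proper prefix of another. Then \eqref{eq:qm} and Fatou's lemma give
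\begin{equation}\label{eq:super}
h(g)\ge C^{-1}\sum_{\omega\in\mathcal U}w(\omega)\,h\big(\Psi(\omega)^{-1}g\big).
\end{equation}
Let $\mathcal U_g$ be the set of words with image $g$ which have no proper prefix with image $g$. Let $U(g)$ be their total $w$-weight. By \eqref{eq:super}, $h(gg')\ge C^{-1}U(g)h(g')$. Since $R_s(g)\le CU(g)R_s(\id)$, we also have $h(g)\le CU(g)$. Therefore
\begin{equation}\label{eq:supermult}
U(g)\le Ch(g)\qquad\text{and}\qquad h(gg')\ge C^{-2}h(g)h(g').
\end{equation}

Fix $g\ne\id$. Let $\mathcal V$ be the set of words with image $\id$ which have no prefix with image $g$, and let $V_s$ be their total $w_s$-weight. Fix $\tau\in\mathcal U_g$ and a word $\tau'$ with image $g^{-1}$. The words $\omega\tau\tau'\omega'$ with $\omega,\omega'\in\mathcal V$ are distinct, because $\omega\tau$ is the shortest prefix with image $g$. Hence $V_s^2=O(R_s(\id))$, and so $V_s=o(R_s(\id))$. From $R_s(\id)\le V_s+CU(g)R_s(g^{-1})$ we deduce $1\le C^2h(g)h(g^{-1})$. Together with \eqref{eq:supermult}, this gives
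\[
h(g^{-1})\asymp h(g)^{-1}\qquad\text{and}\qquad h(gg')\asymp h(g)h(g').
\]

So $w'(\omega):=w(\omega)/h(\Psi(\omega))$ satisfies $w'(\omega\tau)\asymp w'(\omega)w'(\tau)$. Put $Z_n':=\sum_{\omega\in I^n}w'(\omega)$. By \eqref{eq:super} with $\mathcal U=I^n$ and $g=\id$, the sequence $Z'_n$ is bounded. It is submultiplicative up to a constant, and $\sum_nZ'_n=\infty$ by hypothesis, so it cannot decay exponentially. Hence $Z'_n\asymp1$.

\emph{Step 2: a weak Bernoulli measure.} Give $I^n$ the probability measure $w'/Z'_n$. A word $\omega$ occurs at any given admissible position with probability $\asymp w'(\omega)$. Average over the position, and let $n\to\infty$ along a subsequence for which all these averages converge. Since $Z'_1<\infty$, dominated convergence shows that the limits define a stationary probability measure $\PP$ on $I^{\Z}$ with $\PP[\omega]\asymp w'(\omega)$. Thus $\PP$ has a density $\rho\asymp1$ with respect to $\PP^\otimes$.

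It is well known that this implies the weak Bernoulli property (cf.\ \cite{Br2}); here is the argument. Let $B$ be a tail event of the future. Then $\PP(A\cap B)\ge c\,\PP(A)\PP(B)$ for all cylinders $A$, with a fixed $c>0$, and hence for all events $A$. Taking $A=B^c$ shows that the tail is trivial. By reverse martingale convergence, $\E^\otimes[\rho\mid\cF_{(-\infty,0)\cup[n,\infty)}]\to1$ in $L^1(\PP^\otimes)$. This means that $\beta(n)\to0$.

\emph{Step 3: conclusion.} The events $B_n:=\{\Psi(x_0\cdots x_{n-1})=\id\}$ satisfy $\sum_n\PP(B_n)=\infty$ and $\PP(B_n\cap B_{n+m})\asymp\PP(B_n)\PP(B_m)$. By the second moment method, infinitely many of them occur with positive probability. So the walk with increments $\Psi(x_n)$ is recurrent, and Theorem \ref{thm:main} provides $H$ and $u$. Since $\PP$ is equivalent to $\PP^\otimes$, property (3) forces $u$ to be constant. Then $u\Psi(i)u^{-1}\in H$ for all $i\in I$. Hence $G=H$ is recurrent. \qed

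\subsection{Proof of Theorem \ref{thm:geom}}

We may assume that $\Gamma$ is not virtually cyclic. Since $N$ is of divergence type, it is infinite. We use the notation of Subsection \ref{sub:contr} with $f\in N$. We shall construct a free semigroup in $\Gamma$ to which Theorem \ref{thm:weights} applies. The exact form of \eqref{eq:SP}, which was also used for a growth problem in \cite{AC}, is what makes the semigroup free.

Fix $B\in\mathbf Y\setminus\{Y_0\}$, and put $A:=f^{-k}B$ for a large $k$. Let $U$ and $V$ be the $\equiv_{Y_0}$-classes of $A$ and of $B$. Then $d_{Y_0}$ takes a constant value $\Lambda$ on $U\times V$. The projections to $Y_0$ of the members of $U$ lie within a distance of $\pi_{Y_0}(A)$ which is bounded independently of $k$, and likewise for $V$ and $B$. We take $k$ so large that $\Lambda>2\theta_0$ and that these two sets of projections are more than $\alpha$ apart. Define
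\[
S:=\{g\in\Gamma:gY_0\in V,\ g^{-1}Y_0\in U\},\qquad E_0:=\{g\in E:gU=U,\ gV=V\}.
\]
The group $E_0$ is finite by properness, and $E_0SE_0=S$.

\emph{Step 1: $S$ is a semigroup on which length is almost additive.} Let $g\in S$ and $Z\in gV$. Since $Y_0\in gU$, we have $d_{gY_0}(Z,Y_0)=\Lambda$. By \eqref{eq:SP}, $Z\equiv_{Y_0}gY_0$. Thus $gV\subset V$. In the same way $g^{-1}U\subset U$, and so $S$ is a semigroup. For $g,h\in S$, the points $g^{-1}o$ and $ho$ lie on members of $U$ and of $V$ respectively. Their projections to $Y_0$ lie in a fixed bounded set and are more than $\alpha$ apart. By \eqref{eq:proj}, there is a constant $C$ with
\begin{equation}\label{eq:add}
|gh|\ge|g|+|h|-C\quad\text{for all }g,h\in S.
\end{equation}

\emph{Step 2: unique factorisation.} A factorisation $g=g_1\cdots g_n$ in $S$ gives $n-1$ distinct sets $Y=g_1\cdots g_iY_0$ with $d_Y(Y_0,gY_0)=\Lambda$. So $n$ is bounded in terms of $g$, and every element of $S$ is a product of irreducible elements. Let $I$ contain one irreducible element from each coset $gE_0$ of irreducible elements. Let $S_0$ be the semigroup generated by $I$. Then $S=S_0E_0$.

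We show that $S_0$ is free on $I$. Suppose that $gh=g'h'$ with $g,g'\in I$ and $h,h'\in S\cup\{\id\}$. It suffices to prove that $g=g'$. If one of $h,h'$ is trivial, then so is the other, by irreducibility. Otherwise put $Y:=gY_0$, $Y':=g'Y_0$ and $Z:=ghY_0$. Then
\[
Y_0\in gU\cap g'U,\qquad Z\in gV\cap g'V,\qquad d_Y(Y_0,Z)=d_{Y'}(Y_0,Z)=\Lambda .
\]
If $Y=Y'$, then $gU=g'U$ and $gV=g'V$, since these are classes of $\equiv_Y$. So $g^{-1}g'\in E_0$, and $g=g'$.

Suppose that $Y\ne Y'$. By the triangle inequality, $d_Y(Y_0,Y')>\theta_0$ or $d_Y(Z,Y')>\theta_0$. In the second case \eqref{eq:SP} gives $Z\equiv_{Y'}Y$, and so $d_{Y'}(Y_0,Y)=\Lambda$. After exchanging $g$ and $g'$ if necessary, we may thus assume that $d_Y(Y_0,Y')>\theta_0$. Then $Y_0\equiv_{Y'}Y$, so $Y\in g'U$ and $d_{Y'}(Z,Y)=\Lambda$. A further use of \eqref{eq:SP} gives $Z\equiv_YY'$, so $Y'\in gV$. Hence $g^{-1}g'\in S$, which contradicts the irreducibility of $g'$.

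\emph{Step 3: every element is close to $S$.} This is a variant of Yang's extension lemma \cite{Ya}. Write $B=\gamma Y_0$. Let $s_1,s_2,s_3\in N$ be powers of $\gamma f\gamma^{-1}$ such that $d_B(s_i^{-1}Y_0,s_j^{-1}Y_0)>2\theta_0$ for $i\ne j$. We claim that each $Z\in\mathbf Y$ satisfies $s_iZ\in V$ for all but at most one $i$. This is clear if $Z=B$. Otherwise $d_B(s_iZ,Y_0)=d_B(Z,s_i^{-1}Y_0)>\theta_0$ for all but at most one $i$, and \eqref{eq:SP} gives $s_iZ\equiv_{Y_0}B$.

In the same way, we find $t_1,t_2,t_3\in N$ such that each $Z$ satisfies $t_j^{-1}Z\in U$ for all but at most one $j$. Given $g\in\Gamma$, each of the two conditions defining $S$ fails for at most three of the nine elements $s_igt_j$. So one of these elements lies in $S$.

\emph{Step 4: conclusion.} Let $\Psi:\Gamma\to G:=\Gamma/N$ be the quotient map, and put $G_0:=\Psi(S_0)$. By Step 3, $G=\Psi(S)=G_0\Psi(E_0)$. For $g\in G_0$, write $g^{-1}=g'z$ with $g'\in G_0$ and $z\in\Psi(E_0)$. Then $z^{-1}=gg'\in G_0$. Since $z$ has finite order, $z\in G_0$, and so $g^{-1}\in G_0$. Thus $G_0$ is a subgroup of finite index in $G$.

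Put $w_s(g):=\e^{\varphi(g)-(\delta+s)|g|}$, where $\delta$ is the critical exponent of $N$. By \eqref{eq:add} and coarse additivity, these weights satisfy \eqref{eq:qm} on $S_0=I^*$. For $s>0$ they are summable over $N\cap S_0$. Multiplication by a fixed element on either side changes $w_0$ by a bounded factor. By Step 3, the sum of $w_0$ over $N\cap S$ therefore diverges. So, for some $z\in E_0$, the sum over $\{g\in S_0:gz\in N\}$ diverges. In particular $\Psi(z)\in G_0$. Multiplying on the right by a fixed element of $S_0$ with image $\Psi(z)$, we see that the sum over $N\cap S_0$ diverges. By Theorem \ref{thm:weights}, $G_0$ is recurrent, and hence so is $\Gamma/N$. \qed

\begin{thebibliography}{BBFS}
\bibitem[Aa]{Aa} J. Aaronson, \emph{An introduction to infinite ergodic theory}, Amer. Math. Soc., 1997.
\bibitem[AW]{AW} J. Aaronson and B. Weiss, \emph{On the bounded cohomology of ergodic group actions}, arXiv:1712.05196.
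\bibitem[AC]{AC} G. Arzhantseva and C. Cashen, \emph{Cogrowth for group actions with strongly contracting elements}, arXiv:1803.05782.
\bibitem[Be]{Be} H. Berbee, \emph{Random walks with stationary increments and renewal theory}, Math. Centre Tracts 112, Amsterdam, 1979.
\bibitem[BBFS]{BBFS} M. Bestvina, K. Bromberg, K. Fujiwara and A. Sisto, \emph{Acylindrical actions on projection complexes}, Enseign. Math. 65 (2019); arXiv:1711.08722.
\bibitem[Br1]{Br1} R. Bradley, \emph{On the dissipation of partial sums from a stationary strongly mixing sequence}, Stochastic Process. Appl. 54 (1994), 281--290.
\bibitem[Br2]{Br2} R. Bradley, \emph{Basic properties of strong mixing conditions. A survey and some open questions}, Probab. Surv. 2 (2005), 107--144.
\bibitem[CS]{CS} T. Coulhon and L. Saloff-Coste, \emph{Isop\'erim\'etrie pour les groupes et les vari\'et\'es}, Rev. Mat. Iberoamericana 9 (1993), 293--314.
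\bibitem[Co]{Co} R. Coulon, \emph{Patterson--Sullivan theory for groups with a strongly contracting element}, arXiv:2206.07361.
\bibitem[GS]{GS} V. Golodets and S. Sinel'shchikov, \emph{Locally compact groups appearing as ranges of cocycles of ergodic $\Z$-actions}, Ergodic Theory Dynam. Systems 5 (1985), 47--57.
\bibitem[GT]{GT} J. Gomez and D. Terhesiu, \emph{On multidimensional infinite dihedral group extensions of Gibbs Markov maps}, arXiv:2601.08961.
\bibitem[Gu]{Gu} Y. Guivarc'h, \emph{Propri\'et\'es ergodiques, en mesure infinie, de certains syst\`emes dynamiques fibr\'es}, Ergodic Theory Dynam. Systems 9 (1989), 433--453.
\bibitem[GR]{GR} Y. Guivarc'h and C. R. E. Raja, \emph{Recurrence and ergodicity of random walks on linear groups and on homogeneous spaces}, arXiv:0908.0637.
\bibitem[HLY]{HLY} Z. He, J. Liu and W. Yang, \emph{Large quotients of group actions with a contracting element}, arXiv:2007.15825.
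\bibitem[Ja]{Ja} J. Jaerisch, \emph{Recurrence and pressure for group extensions}, Ergodic Theory Dynam. Systems 36 (2016), 108--126.
\bibitem[Ke]{Ke} H. Kesten, \emph{The Martin boundary of recurrent random walks on countable groups}, Proc. Fifth Berkeley Sympos., Vol. II, 1967, 51--74.
\bibitem[LP]{LP} J. Lee and Y. Peres, \emph{Harmonic maps on amenable graphs and a diffusive lower bound for random walks}, Ann. Probab. 41 (2013), 3392--3419.
\bibitem[MY]{MY} K. Matsuzaki and Y. Yabuki, \emph{The Patterson--Sullivan measure and proper conjugation for Kleinian groups of divergence type}, Ergodic Theory Dynam. Systems 29 (2009), 657--665.
\bibitem[MYJ]{MYJ} K. Matsuzaki, Y. Yabuki and J. Jaerisch, \emph{Normalizer, divergence type and Patterson measure for discrete groups of the Gromov hyperbolic space}, arXiv:1511.02664.
\bibitem[PPS]{PPS} F. Paulin, M. Pollicott and B. Schapira, \emph{Equilibrium states in negative curvature}, Ast\'erisque 373 (2015).
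\bibitem[Re]{Re} M. Rees, \emph{Checking ergodicity of some geodesic flows with infinite Gibbs measure}, Ergodic Theory Dynam. Systems 1 (1981), 107--133.
\bibitem[Sc]{Sc} K. Schmidt, \emph{Recurrence of cocycles and stationary random walks}, arXiv:math/0608221.
\bibitem[Va]{Va} N. Varopoulos, \emph{Th\'eorie du potentiel sur des groupes et des vari\'et\'es}, C. R. Acad. Sci. Paris S\'er. I 302 (1986), 203--205.
\bibitem[Wo]{Wo} W. Woess, \emph{Random walks on infinite graphs and groups}, Cambridge Univ. Press, 2000.
\bibitem[Ya]{Ya} W. Yang, \emph{Statistically convex-cocompact actions of groups with contracting elements}, Int. Math. Res. Not. (2019), 7259--7323.
\bibitem[Yo]{Yo} K. Yoshihara, \emph{Some estimates of the concentration function of sums of absolutely regular sequences}, Yokohama Math. J. 27 (1979), 57--61.
\bibitem[Zi]{Zi} R. Zimmer, \emph{Amenable ergodic group actions and an application to Poisson boundaries of random walks}, J. Funct. Anal. 27 (1978), 350--372.
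\end{thebibliography}

\end{document}
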